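\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corol}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{question}{Question}

\def\Rr{\mathbf{R}}
\def\Zz{\mathbf{Z}}
\let\epsi\varepsilon
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Ricci flow without surgery on open 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an open orientable $3$-manifold carries an immortal Ricci flow of bounded geometry whose systole grows faster than $\sqrt t$ if and only if it is an increasing union of handlebodies. The flow can be chosen with curvature at most $C/t$ and injectivity radius at least $\sqrt t/C$, where $C$ is universal. In particular, every contractible $3$-manifold, including Whitehead's, carries a noncollapsed Ricci flow of Type~III. The proof rests on a local construction which makes a graph grow faster than the parabolic scale.
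\end{abstract}

\section{Introduction}

On a closed $3$-manifold, a Ricci flow which exists for all time reveals the geometric decomposition. This was discovered by R.~Hamilton~\cite{Ha} under a curvature hypothesis, and proved in general by G.~Perelman~\cite{P1,P2}. Conversely, by work of R.~Bamler~\cite{Ba}, the surgeries on a closed aspherical $3$-manifold eventually stop. From then on the flow is of \emph{Type III}, i.e.\ its curvature is $O(1/t)$.

L.~Bessi\`eres, G.~Besson and S.~Maillot~\cite{BBM1} brought these methods to open $3$-manifolds, in order to find geometric conditions which exclude wild topology. They built a flow with surgery from any metric of bounded geometry, and classified the manifolds on which such a metric has uniformly positive scalar curvature. The scalar curvature side of their programme has since been carried much further; see~\cite{Wa,CLX,YZ} and the classification in~\cite{Cl}.

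Much less is known about flows which do not become extinct. For cusp-like ends the picture resembles the closed one~\cite{BBM2}. For general ends, two basic questions arise. Which open $3$-manifolds carry a Ricci flow that never needs surgery? Does such a flow exclude wild topology, at least when it is noncollapsed and of Type~III? We answer the first question for flows whose short loops are eventually contractible, which includes all flows on simply connected manifolds. The answer to the second turns out to be negative.

A metric has \emph{bounded geometry} if it is complete, with bounded curvature and positive injectivity radius. By an \emph{immortal flow} we mean a smooth Ricci flow $g(t)$, $t\in[0,\infty)$, such that $g(0)$ has bounded geometry and the curvature is bounded on compact time intervals. The \emph{systole} $\sys(g)\in(0,+\infty]$ is the infimum of the lengths of noncontractible loops. A manifold is an \emph{increasing union of handlebodies} if it is exhausted by compact handlebodies, each contained in the interior of the next. There is no restriction on their genera or on the inclusions.

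\begin{theo}\label{thm:main}
There is a universal constant $C$ such that, for every open $3$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is an increasing union of handlebodies;
\item[(ii)] $M$ carries an immortal flow with $\limsup_{t\to\infty}\sys(g(t))/\sqrt t=+\infty$;
\item[(iii)] $M$ carries an immortal flow with
$$|\Rm|\le \frac{C}{1+t},\qquad \inj(g(t))\ge \frac{\sqrt{1+t}}{C},\qquad \lim_{t\to\infty}\frac{\sys(g(t))}{\sqrt t}=+\infty .$$
\end{enumerate}
\end{theo}

Condition (i) holds exactly when $\pi_2M=0$ and $\pi_1M$ is locally free (cf.\ Lemma~\ref{lem:topo}). In the simply connected case the systole plays no role, and we get:

\begin{corol}\label{cor:contr}
A simply connected open $3$-manifold carries an immortal flow if and only if it is contractible. It then carries a noncollapsed one of Type~III.
\end{corol}

This applies to the Whitehead manifold and to D.~McMillan's uncountable family~\cite{Mc2}. By contrast, $\Rr^3$ is the only contractible $3$-manifold with a complete metric of nonpositive sectional curvature, or of nonnegative scalar curvature~\cite{YZ}. To our knowledge, no immortal flow was known on any other contractible $3$-manifold. We do not settle the existence of immortal flows on open manifolds which contain closed incompressible surfaces; see Section~\ref{sec:open}.

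The substance of the theorem is the implication (i)$\Rightarrow$(iii). Let us explain the difficulty. In the Whitehead manifold there is a compact set which lies in no ball. Along a flow as in (iii), its diameter must keep up with the injectivity radius forever. The same holds for infinitely many nested sets, each knotted in the next.

We concentrate all the nontrivial geometry of a handlebody near a graph. Around each edge we place a \emph{stretcher}. Transversally to the edge, this is a plane with a long thin finger. The edge sits at the tip of the finger, where lengths along it are reduced by a factor $e^{-D}$. Ricci flow absorbs the finger in a time polynomial in $D$, and leaves an almost Euclidean metric in which the edge is about $e^D$ times longer. Thus the graph has grown relative to the parabolic scale. After enough repetitions it is so long and thin that it can be tied into any prescribed shape at negligible cost. We tie it as the next handlebody requires, and start again.

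For this to work, the scales of successive stretchers must differ by much less than $e^D$. The usual stability estimate for Ricci flow loses an exponential factor and is useless here. We obtain a polynomial one from an inequality of G.~Anderson and B.~Chow~\cite{AC}, which is special to dimension~$3$.

Several ingredients have precedents. Shortening a curve by warping is the idea behind the examples of Lee--Naber--Neumayer~\cite{LNN} and the drawstrings of Kazaras--Xu~\cite{KX}. The fast retraction of thin fingers on surfaces was exploited by Giesen--Topping~\cite{GT}. Warped product flows were studied by List~\cite{Li} and Lott--Sesum~\cite{LS}. The use of the Anderson--Chow inequality for nonlinear stability follows Bamler--Kleiner~\cite{BK}. The implication (ii)$\Rightarrow$(i) adapts arguments of Hamilton~\cite{Ha} and McMillan~\cite{Mc1}.

\medskip
\emph{Manifolds are connected and orientable. The letters $C,c$ denote positive universal constants, which may change from line to line and never depend on the parameter $D$.}
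\medskip

Since (iii)$\Rightarrow$(ii) is trivial, two implications remain. Section~\ref{sec:obs} proves (ii)$\Rightarrow$(i). In Section~\ref{sec:models} we reduce (i)$\Rightarrow$(iii) to Propositions A, B and C, whose proofs occupy Sections~\ref{sec:stab} to~\ref{sec:BC}. The standard facts we use are stated in the appendix.

\section{Minimal surfaces and handlebodies}\label{sec:obs}

Let $\Sigma$ be a closed orientable surface. Call a map $\Sigma\to M$ \emph{essential} if either $\Sigma=S^2$ and the map is not null-homotopic, or $\Sigma\ne S^2$ and the map is $\pi_1$-injective.

\begin{lem}\label{lem:topo}
An open $3$-manifold which receives no essential map is an increasing union of handlebodies.
\end{lem}

\begin{proof}
By the Poincar\'e conjecture, $M$ is irreducible. It suffices to show that a compact connected submanifold $W_0$ lies in the interior of a handlebody. By the loop theorem we can compress its boundary repeatedly until only spheres remain. This gives submanifolds $W_0,\dots,W_n$, possibly disconnected, where either $W_i\subset W_{i+1}$ or $W_i$ is $W_{i+1}$ with a $1$-handle attached.

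Since $M$ is open and irreducible, $W_n$ lies in a disjoint union of balls. Suppose that $W_{i+1}$ lies in the interior of a disjoint union $V$ of handlebodies, and that $W_i$ has an extra $1$-handle. Make the core of the handle transverse to $\partial V$. Adding to $V$ a thin neighbourhood of this arc gives a disjoint union of handlebodies, which contains $W_i$ after an isotopy. We conclude by descending induction.
\end{proof}

\begin{lem}\label{lem:min}
Let $(M,g)$ have bounded geometry, with all derivatives of the curvature bounded. Assume that essential maps $\Sigma\to M$ exist, and let $\mathcal A$ be the infimum of their areas. For every $\eta>0$ there is an essential branched immersion of area at most $\mathcal A+\eta$ such that
$\int_\Sigma \sec_g(T\Sigma)\ge 2\pi\chi(\Sigma)-\eta$.
\end{lem}

\begin{proof}
Let $f\ge0$ be a proper smooth function whose derivatives of positive order are bounded, and put $g_\epsi=(1+\epsi f)g$. Fix an essential map $\varphi$ whose $g_\epsi$-area is less than $\mathcal A+\eta/2$ for all small $\epsi$.

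By~\cite{CG}, $M$ is exhausted by compact domains $W$ whose boundaries have collars of uniformly bounded geometry for $g$. Smooth the double of $(W,g_\epsi)$ within these collars. As $W$ grows, the factor $1+\epsi f$ tends to infinity there. So on the modified region the curvature tends to $0$ and the injectivity radius to infinity. By the monotonicity formula, for large $W$ no closed minimal surface of area at most $\mathcal A+\eta$ meets this region.

We apply the existence theory in the double. If $\Sigma\neq S^2$, there is a branched immersion of least area among maps with the same action on $\pi_1$ as $\varphi$~\cite{SY}. If $\Sigma=S^2$, there are branched minimal spheres of total area at most $\mathcal A+\eta$ whose classes generate a $\pi_1$-module containing $[\varphi]$~\cite{SU}. One of them stays essential when the double is folded onto $W\subset M$. In both cases we obtain an essential branched minimal immersion in $(M,g_\epsi)$ of area at most $\mathcal A+\eta$.

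The Gauss equation and the Gauss--Bonnet formula give $\int\sec_{g_\epsi}(T\Sigma)\,dA_{g_\epsi}\ge2\pi\chi(\Sigma)$. The first two derivatives of $\log(1+\epsi f)$ are $O(\epsi)$, so $\sec_{g_\epsi}dA_{g_\epsi}=(\sec_g+O(\epsi))\,dA_g$. It remains to take $\epsi$ small.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(i)]
Suppose that there is an essential map $\Sigma\to M$. Define $\mathcal A(t)$ using $g(t)$, and write $\chi=\chi(\Sigma)$. The area of a fixed branched immersion has derivative $-\int(R/2+\sec(T\Sigma))$. Its second derivative is bounded by a multiple of the area, locally uniformly in $t>0$. Since $R\ge-3/(2t)$, Lemma~\ref{lem:min} shows that the locally Lipschitz function $\mathcal A$ satisfies $\mathcal A'\le 3\mathcal A/(4t)-2\pi\chi$ almost everywhere. Hence
$$\mathcal A(t)\le \mathcal A(1)\,t^{3/4}-8\pi\chi\,(t-t^{3/4})\qquad(t\ge1).$$
If $\chi=2$, the right-hand side becomes negative, which is absurd. Otherwise, apply the systolic inequality for surfaces~\cite{He} to small perturbations of the pulled-back metrics. It gives $\sys(g(t))^2\le2\mathcal A(t)=O(t)$, contrary to (ii). Lemma~\ref{lem:topo} now yields (i).
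\end{proof}

\section{Models and hosts}\label{sec:models}

\subsection{Definitions}

Let $\epsi_0$ be the constant of the appendix and put $\epsi_1=\epsi_0/100$. Let $\alpha$ be the universal exponent of Lemma~\ref{lem:stab} below. We work with a large parameter $D$, fixed once and for all at the end, and set
$$\mu=D^{5(34\alpha+50)} .$$
The Euclidean metric is denoted by $g_E$. An \emph{$\ell$-graph} is a finite connected union $\Gamma$ of edges of the cubical lattice $\ell\Zz^3\subset\Rr^3$. We write $N_r(\Gamma)$ for its closed Euclidean $r$-neighbourhood. For $r\le\ell/4$ this is a handlebody, canonically independent of $r$ and $\ell$ up to isotopy. Every handlebody arises in this way.

\begin{defi}
A flow is \emph{$K$-regular} at time $t>0$ if $|\Rm|\le K/t$ and every ball of radius $\sigma\le\sqrt{t/K}$ has volume at least $\sigma^3/K$.
\end{defi}

\begin{defi}
Given $r>0$, put $\rho=\mu r$ and $\tau=(r/2D)^2$. A \emph{model} $(\Gamma,\ell,r,G)$ consists of an $\ell$-graph $\Gamma$ with $\ell\ge10\rho$, and a metric $G$ on $\Rr^3$ equal to $g_E$ outside $N_r(\Gamma)$, such that:
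\begin{enumerate}
\item the Ricci flow $G(t)$ exists on $[0,2\tau]$;
\item there is a diffeomorphism $\psi$ supported in $N_r(\Gamma)$ with $|\psi^*G(\tau)-g_E|\le\epsi_1$.
\end{enumerate}
The model is \emph{admissible} if $G(t)$ is $D^{14}$-regular on $(0,2\tau]$.
\end{defi}

\begin{defi}
A \emph{host} for this model is a complete riemannian $3$-manifold $(X,H)$ with
$$\inj\ge\rho,\qquad|\nabla^j\Rm|\le\rho^{-2-j}\quad(j\le10),$$
together with an isometric embedding of $(N_\rho(\Gamma),g_E)$, which we treat as an inclusion. We denote by $H[G]$ the metric equal to $G$ on $N_\rho(\Gamma)$ and to $H$ elsewhere.
\end{defi}

We fix a universal $c_0>0$ so small that the following holds on $[0,c_0\rho^2]$ for every host. The flow $H(t)$ exists, stays $\epsi_1$-close to $H$, and satisfies $|\nabla^j\Rm|\le C\rho^{-2-j}$ for $j\le5$. Moreover, by~\eqref{eq:k2}, small Ricci--DeTurck perturbations of $H(t)$ at most double in size.

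\begin{defi}
A model $(\Gamma',\ell',r',G')$ is a \emph{successor} of $(\Gamma,\ell,r,G)$ if $r'\ge2\rho$ and:
\begin{enumerate}
\item $G'=H[G]$ for some host $(\Rr^3,H)$;
\item $N_{r'/2}(\Gamma')$ contains the image of $N_\rho(\Gamma)$ and the support of $H-g_E$;
\item $G'(t)$ is $D^{13}$-regular on $[2\tau,2\tau']$.
\end{enumerate}
\end{defi}

\subsection{Three propositions}

The following statements hold for all sufficiently large $D$. The first says that a host soon forgets a model grafted into it.

\begin{propA}
Let $(X,H)$ be a host for an admissible model $(\Gamma,\ell,r,G)$. The flow $g(t)$ of $H[G]$ exists on $[0,c_0\rho^2]$, and has the following properties.
\begin{enumerate}
\item If $G(t)$ is $D^{13}$-regular at some time $t\le2\tau$, then $g(t)$ is $D^{14}$-regular at that time. On $[2\tau,c_0\rho^2]$, $g(t)$ is $C$-regular.
\item On $[\tau,c_0\rho^2]$ we have $g(t)=\chi_t^*(H(t)+k(t))$, where $k$ is a Ricci--DeTurck perturbation of $H(t)$ with $|k(\tau)|\le2\epsi_1$. The diffeomorphism $\chi_t$ moves points outside $N_\rho(\Gamma)$ by at most $C\rho$.
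\item On $[c_0\rho^2/2,c_0\rho^2]$ we have $|k|\le C\mu^{-1/5}$.
\end{enumerate}
\end{propA}

The second lengthens the graph, and the third ties it.

\begin{propB}
There are $\Lambda_0,B$, depending only on $D$, such that every admissible model with $\ell/r\ge\Lambda_0$ has a successor with
$$r'=2D^{18}\rho,\qquad\ell'/r'\ge2\ell/r .$$
The handlebody $N_{r'}(\Gamma')$ is obtained from $N_r(\Gamma)$ by adding a collar, and the host metric is $B$-bi-Lipschitz to $g_E$.
\end{propB}

\begin{propC}
Let $\Gamma_1,\Gamma_1'$ be $1$-graphs, let $f$ be an embedding of $N_{1/4}(\Gamma_1)$ into the interior of $N_{1/4}(\Gamma_1')$, and let $\Lambda\ge10\mu$. Every admissible model with $\Gamma=\ell\Gamma_1$ and $\ell/r\ge\Lambda_1(D,f,\Lambda)$ has a successor with
$$\Gamma'=\ell'\Gamma_1',\qquad\ell'/r'=\Lambda .$$
The inclusion $N_r(\Gamma)\subset N_{r'}(\Gamma')$ is isotopic to $f$, and the host metric is $\epsi_1$-close to $g_E$.
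\end{propC}

\subsection{Proof of (i)$\Rightarrow$(iii) assuming Propositions A, B, C}

\paragraph{Step 1: chains of models.}
Consider models $(\Gamma_j,\ell_j,r_j,G_j)$, each a successor of the previous one, with $G_0=g_E$ and $G_{j+1}=H_j[G_j]$. We claim that they are all admissible.

For $i<j$, replace $G_j$ by $g_E$ on $N_{\rho_i}(\Gamma_i)$. The resulting metric is assembled from $H_i,\dots,H_{j-1}$, which overlap along the flat shells $N_{\rho_m}(\Gamma_m)\setminus N_{r_m}(\Gamma_m)$, $i<m<j$. These shells are much wider than $\rho_i$. So this metric is a host for the $i$-th model, and grafting $G_i$ into it gives back $G_j$.

Put $\tau_{-1}=0$. The flow $G_i(t)$ is $D^{13}$-regular on $(2\tau_{i-1},2\tau_i]$. If the $i$-th model is admissible, Proposition~A shows that $G_j(t)$ is $D^{14}$-regular on this interval. On $[2\tau_{j-1},2\tau_j]$ it is $D^{13}$-regular by definition. The claim follows by induction on $j$.

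\paragraph{Step 2: the flow.}
Let $V_1\subset V_2\subset\cdots$ be handlebodies exhausting $M$. Identify each with the neighbourhood of a $1$-graph. Start with a flat model for $V_1$ with $\ell/r\ge\Lambda_0$. Given a model for $V_n$, apply Proposition~B repeatedly until Proposition~C can be applied to the inclusion $V_n\subset V_{n+1}$ with $\Lambda=\max(\Lambda_0,10\mu,n)$. This gives a model for $V_{n+1}$. By Step~1 the process never stops, and $\ell_j/r_j\to\infty$.

By the isotopy extension theorem, the increasing union of the handlebodies $P_j=N_{r_j}(\Gamma_j)$ is diffeomorphic to $M$. It carries a metric $g$ equal to $G_j$ on $N_{\rho_j}(\Gamma_j)$ for each $j$. This metric is complete, because the widths of the flat shells tend to infinity.

Let $\hat H_j$ be the metric on $M$ obtained by replacing $g$ by $g_E$ on $N_{\rho_j}(\Gamma_j)$. As in Step~1, it is a host for the $j$-th model, and $g=\hat H_j[G_j]$. By Proposition~A, the flow $g(t)$ exists on $[0,2\tau_j]$ and is $D^{14}$-regular on $(2\tau_{j-1},2\tau_j]$, for every $j$. Hence it is immortal and $D^{14}$-regular at all times. By~\cite{CGT}, its injectivity radius is at least a fixed multiple of $\sqrt t$. The flow $g(1+t)$ therefore satisfies the first two estimates of (iii).

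\paragraph{Step 3: the systole.}
We first show that $\sys(\hat H_j)/r_j\to\infty$. The metrics $\hat H_j$ and $\hat H_{j+1}$ agree outside $P_{j+1}$, and we may assume that they are always $B$-bi-Lipschitz. Fix $L$, and choose $m$ with $\mu^m>L$. Let $\gamma$ be a loop of $\hat H_j$-length at most $Lr_j<r_{j+m}$.

If $\gamma$ misses $P_{j+m}$, it is shorter than the injectivity radius of $\hat H_{j+m}$, hence contractible. Otherwise it lies in $N_{2r_{j+m}}(\Gamma_{j+m})$, and its Euclidean length is at most $B^mLr_j$. For large $j$ this is less than $\ell_{j+m}/10$. Then $\gamma$ lies in the neighbourhood of a tree, and is again contractible.

Now let $t\in[\tau_j,\tau_{j+1}]$. By Proposition~A, $g(\tau_j)$ is isometric to a metric which is $4\epsi_1$-close to $\hat H_j$. If the next model comes from Proposition~B, then $\tau_{j+1}/\tau_j$ depends only on $D$. By the curvature bound, $g(t)$ is uniformly bi-Lipschitz to $g(\tau_j)$.

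If the next model comes from Proposition~C, then $g(\tau_j)$ is isometric to a metric which is $10\epsi_1$-close to $\hat H_{j+1}(\tau_j)$. This perturbation at most doubles before time $\tau_{j+1}$. So $g(t)$ is isometric to a metric $2$-bi-Lipschitz to $\hat H_{j+1}$, while $\sqrt t\le r_{j+1}$. In both cases $\sys(g(t))/\sqrt t\to\infty$. \qed

\section{Polynomial stability}\label{sec:stab}

We use the notation of the appendix: $\bar g(t)$ is a family of background metrics, $E=\partial_t\bar g+2\Ric$ is its error, and $k$ is a Ricci--DeTurck perturbation. What matters in the next lemma is that the exponent does not depend on $K$.

\begin{lem}\label{lem:stab}
There is a universal integer $\alpha\ge1$ with the following property. Let $K\ge1$ and $K^3e\le c$. Put $\omega(t)=(t/t_2)^\alpha$. Assume that on $[t_1,t_2]$, for $j\le5$,
$$|\nabla^j\Rm|\le(K/t)^{1+j/2},\quad|\nabla^jE|\le e\,\omega\,t^{-1-j/2},\quad|\Rm|\le2A(R+2A/t).$$
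Suppose either that $t_1=0$ and $k(0)=0$, or that $t_1>0$ and $k$ exists on $[t_1,2t_1]$ with $|k|\le e\omega$. Then $k$ exists up to time $t_2$, and for $t\ge2t_1$,
$$(t/K)^{m/2}|\nabla^mk|\le CKe\,\omega\qquad(m=0,1,2).$$
\end{lem}

\begin{proof}
Let $\nu$ be the largest value of $\Rm(h,h)$ on symmetric $2$-tensors $h$ of norm one. The Anderson--Chow inequality~\eqref{eq:AC} gives $\nu R\le|\Ric|^2$. Set $P=R+(2A+1)/t$, so that
$$1\le tP\le CK,\qquad|\Rm|\le2AP .$$
Write $\Box=\partial_t-\Delta$. We have $\Box R\ge2|\Ric|^2-C(|\nabla^2E|+|\Rm||E|)\ge2|\Ric|^2-t^{-2}$. Therefore
$$(\Box-2\nu)P\ge-Ct^{-2}-C|\Rm|/t\ge-\alpha P/t$$
for a universal integer $\alpha$, which we now fix. The function $\Phi=\omega tP$ then satisfies
$$\omega\le\Phi\le CK\omega,\qquad(\Box-2\nu)\Phi\ge\Phi/t\ge\omega/t .$$

Let $y(t)$ be the supremum of $|k|/\omega$ up to time $t$. If $t_1=0$, then \eqref{eq:k2} shows that $y\le Ce$ for small $t$. In both cases, $y$ is continuous and initially at most $Ce$. While $y+e\le\epsi_0$, the interior estimate~\eqref{eq:int} with $\sigma^2=t/(4K)$ gives
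$$(t/K)^{m/2}|\nabla^mk|\le C(y+e)\,\omega\qquad(t\ge2t_1).$$
Substituting into~\eqref{eq:k1}, we get $(\Box-2\nu)|k|\le C\big(e+K(y+e)^2\big)\omega/t$. Comparison with a multiple of $\Phi$ yields
$$y\le CK\big(e+K(y+e)^2\big).$$
Since $K^3e$ is small, continuity gives $y\le CKe$ for as long as $k$ exists. In particular $|k|$ stays below $\epsi_0$, so $k$ exists up to $t_2$.
\end{proof}

\section{Proof of Proposition A}

Write $N_s=N_s(\Gamma)$, and let $d$ be the Euclidean distance to $\Gamma$.

\paragraph{Step 1: up to time $2\tau$.}
Choose a cutoff function $\xi$ equal to $1$ on $N_{\rho/3}$ and to $0$ outside $N_{2\rho/3}$, with $|\partial^j\xi|\le C_j\rho^{-j}$. On $[0,2\tau]$ put
$$\bar g(t)=\xi\,G(t)+(1-\xi)\,H(t).$$
Both $G$ and $H$ are Euclidean on $N_\rho\setminus N_r$. By the locality estimate~\eqref{eq:loc}, both flows agree with $g_E$ on $N_{3\rho/4}\setminus N_{\rho/4}$ to every order in $t/\rho^2$. The error $E$ is supported there, so
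$$|\nabla^jE|\le C(t/\rho^2)^\alpha\,t^{-1-j/2}\qquad(j\le5).$$
By admissibility, Shi's estimates and~\eqref{eq:HI}, the hypotheses of Lemma~\ref{lem:stab} hold with $t_1=0$, $t_2=2\tau$, $K=D^{15}$ and $e=C\mu^{-2}$. Since $\bar g(0)=H[G]$, the flow $g(t)$ exists on $[0,2\tau]$ and is the pull-back of $\bar g(t)+k_1(t)$, where
$$|k_1|+\sqrt t\,|\nabla k_1|+t\,|\nabla^2k_1|\le\mu^{-1}.$$
The diffeomorphisms involved move points outside $N_\rho$ by at most $C\sqrt\tau$.

The metric $\bar g(t)$ is almost equal to $G(t)$ on $N_{3\rho/4}$, and to the $C$-regular flow $H(t)$ outside $N_{\rho/4}$. Hence $g(t)$ is $CD^{13}$-regular whenever $G(t)$ is $D^{13}$-regular. This is the first half of Assertion~1.

\paragraph{Step 2: from $\tau$ to $c_0\rho^2$.}
Let $\psi$ be the diffeomorphism in the definition of a model, and set
$$k(\tau)=\psi^*\big(\bar g(\tau)+k_1(\tau)\big)-H(\tau).$$
Then $|k(\tau)|\le2\epsi_1$. By~\eqref{eq:loc}, $|G(\tau)-g_E|\le Cr/d$ where $d\ge2r$. Consequently
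\begin{equation}\label{eq:thin}
|k(\tau)|\le\frac C\mu+\frac{Cr}{r+d}\,\mathbf 1_{N_{\rho/2}} .
\end{equation}
Let $k$ evolve as a Ricci--DeTurck perturbation of $H(t)$. By the choice of $c_0$, it exists up to time $c_0\rho^2$, with $|k|\le4\epsi_1$. By~\eqref{eq:int}, $|\nabla^mk|\le C(t-\tau)^{-m/2}$ for $m=1,2$. So $g(t)$ is $C$-regular for $t\ge2\tau$, and the new diffeomorphisms move points by at most $C\rho$. This proves Assertions~1 and~2.

\paragraph{Step 3: decay.}
We use an energy estimate, in the spirit of~\cite{SSS}. Let $m(t)$ be the supremum of $\rho^{-3}\int|k(t)|^2$ over all $H$-balls of radius $\rho/10$. Since $\ell\ge10\rho$, such a ball comes within $\rho/2$ of at most six edges. Thus \eqref{eq:thin} gives $m(\tau)\le C/\mu$.

Multiply~\eqref{eq:k2} by the square of a cutoff function at scale $\rho$ and integrate by parts. The term in which a derivative falls on the coefficients is at most $C|k||\nabla k|^2$, and is absorbed by $-|\nabla k|^2$. Covering the support of the cutoff by boundedly many balls, we obtain
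$$m(t)\le Cm(\tau)+C\rho^{-2}\int_\tau^tm(s)\,ds .$$
Hence $m(t)\le C/\mu$. For $t\ge c_0\rho^2/2$ we also have $|\nabla k|\le C/\rho$. If $|k|=\delta$ at some point, then $|k|\ge\delta/2$ on a ball of radius $c\delta\rho$, so $\delta^5\le C/\mu$. This is Assertion~3. \qed

\section{The stretcher}\label{sec:str}

Fix a smooth function $\beta\ge0$ supported in $(1,2)$, with $\int\beta=1$. Let $(x,\theta,y)$ be cylindrical coordinates on $\Rr^3$, where $x$ is the distance to the axis. For $\lambda\in[0,1]$ define
$$g_\lambda=\big(1+\lambda D^{10}\beta(x)\big)^2dx^2+x^2d\theta^2+e^{2u}dy^2,\qquad u=-\lambda D\int_x^\infty\beta .$$
This metric equals $g_E$ if $x\ge2$ or $\lambda=0$. On $\{x\le1\}$ it is flat, with lengths along the axis multiplied by $e^{-\lambda D}$. Direct computation gives
\begin{equation}\label{eq:init}
|\nabla u|\le D^{-9},\qquad|\nabla^j\Rm|\le C_jD^{10(j+1)} .
\end{equation}
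Put $T=D^{12}$.

\begin{lem}\label{lem:str}
For large $D$, the flow $g_\lambda(t)$ exists on $[0,2T]$ and has the following properties.
\begin{enumerate}
\item $|\Rm|\le C(1+1/t)$, and balls of radius $\sigma\le1$ have volume at least $c\sigma^3$.
\item There are diffeomorphisms $\Theta_\lambda$ of the $(x,\theta)$-plane, smooth in $\lambda$ and supported in $\{x\le D^7\}$, such that $\Theta_0=\mathrm{id}$ and
$$|(\Theta_\lambda\times\mathrm{id})_*\,g_\lambda(T)-g_E|\le C/D .$$
\end{enumerate}
\end{lem}

\begin{proof}
By uniqueness the flow keeps its symmetries. So it has the form $h+e^{2u}dy^2$, with $h=ds^2+a^2d\theta^2$, where $s$ is the arclength from the axis. Let $\mathcal K$ be the Gauss curvature of $h$, and put $w=a_s$. We take time derivatives at fixed $x$, and only consider times $t\le2T$ at which the flow exists. The equations are
$$\partial_th=-2\mathcal Kh+2\nabla^2u+2\,du\otimes du,\qquad\Box u=0,$$
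where $\Box$ is the heat operator of the $3$-dimensional flow. Since $\Box|\nabla u|^2\le0$, the bound $|\nabla u|\le D^{-9}$ persists. The function $S=2\mathcal K-|\nabla u|^2$ satisfies $\Box S\ge S^2$ (see~\cite{Li,LS}). Hence
\begin{equation}\label{eq:K}
\mathcal K\ge-1/(2t).
\end{equation}

\emph{Step 1: noncollapsing.}
From $a_t=a_{ss}+a_su_s$ and $\partial_t\log ds=a_{ss}/a+u_{ss}+u_s^2$ we compute
$$\mathcal Lw=-u_s^2w,\qquad\mathcal L(a^2)=0,\qquad\text{where }\ \mathcal L=\partial_t-\partial_s^2-(u_s-w/a)\,\partial_s .$$
We have $w=1$ on the axis, and $w\to1$ at infinity by~\eqref{eq:loc}. Initially $0<w\le1$ and $w\ge1-a^2$. The maximum principle therefore gives
$$0<w\le1,\qquad w\ge e^{-D^{-18}t}(1-a^2).$$
In particular $w\ge1/2$ where $a\le1/2$, so $a\ge\min(s,1)/2$. It follows that $h$-balls of radius $\sigma\le1$ have area at least $c\sigma^2$. As $|\nabla u|\le1$, the volume bound follows.

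\emph{Step 2: curvature.}
Suppose that $|\Rm|/(1+1/t)$ is not bounded independently of $D$ and $\lambda$. Choose a sequence of flows and points where this ratio tends to infinity and is at least half its supremum over earlier times. Rescale so that $|\Rm|=1$ at these points. By Step~1 and Hamilton's compactness theorem, a subsequence converges to a complete nonflat ancient flow of bounded curvature, in which every ball of radius $\sigma$ has volume at least $c\sigma^3$. By Hamilton--Ivey pinching its curvature operator is nonnegative. But such a flow has asymptotic volume ratio zero~\cite[11.4]{P1}, a contradiction. This proves Assertion~1, and existence on $[0,2T]$.

\emph{Step 3: the finger disappears.}
By~\eqref{eq:loc}, on $\{x\ge D^7/4\}$ the flow stays within $D^{-100}$ of $g_E$ in $C^2$. Let $\Omega$ be the disc $\{x\le D^7\}$. By the Gauss--Bonnet formula,
$$\frac d{dt}\area(\Omega)=\big[-4\pi(1-w)+2\pi au_s\big]_{\partial\Omega}+\int_\Omega|\nabla u|^2\le D^{-50}+D^{-18}\area(\Omega).$$
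The initial area is at most $\pi D^{14}+4\pi D^{10}$. So the area at time $T$ is at most $\pi D^{14}+CD^{10}$. Since $w\,dA$ integrates to $\pi a^2$ over each centred disc, at time $T$ we get
\begin{equation}\label{eq:excess}
\int_\Omega(1-w)\,dA\le CD^{10}.
\end{equation}
As $w>0$, we may use $z=a^2$ as a coordinate. Then $dA\ge\frac12\,dz\,d\theta$, and by~\eqref{eq:K},
$$\frac{d(w^2)}{dz}=\frac{w_s}a=-\mathcal K\le\frac1{2T}.$$
Suppose that $w^2=1-\delta$ at a point with $x\le D^7/2$. Then $w^2\le1-\delta/2$ on a $z$-interval of length $\delta T$, which is contained in $\Omega$. By~\eqref{eq:excess}, $\delta^2T\le CD^{10}$, that is, $\delta\le C/D$.

Thus $|1-w|\le C/D$ everywhere at time $T$. In particular $\Omega$ has radius at most $2D^7$, and the gradient bound gives $|u|\le CD^{-2}$. Hence
$$g_\lambda(T)=w^{-2}da^2+a^2d\theta^2+e^{2u}dy^2$$
is $C/D$-close to the Euclidean metric in the coordinates $(a,\theta,y)$. We take for $\Theta_\lambda$ the radial map $x\mapsto a(x,T)$, interpolated with the identity on $[D^7/2,D^7]$, where the two are $D^{-90}$-close in $C^1$.
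\end{proof}

\section{Proofs of Propositions B and C}\label{sec:BC}

\subsection{Cutting off a diffeomorphism}

\begin{lem}\label{lem:cut}
Let $G'$ be Euclidean outside $N_{r'/2}(\Gamma')$, and suppose that its flow exists up to $\tau'=(r'/2D)^2$. Assume that $G'(\tau')=\chi^*\hat g$, and that outside $N_{0.6r'}(\Gamma')$,
$$|\hat g-g_E|+\sqrt{\tau'}\,|\partial\hat g|\le C/D,\qquad|\chi-\mathrm{id}|\le C\sqrt{\tau'}/D .$$
Then there is a diffeomorphism $\tilde\chi$ supported in $N_{r'}(\Gamma')$ such that $|\tilde\chi_*G'(\tau')-\hat g|_{\hat g}\le C/D$.
\end{lem}

\begin{proof}
Rescale so that $\tau'=1$. Outside $N_{0.7r'}$, the map $\chi$ is an isometry between two metrics which are $C/D$-close to $g_E$ in $C^1$; for $G'(\tau')$ this follows from~\eqref{eq:loc}. The transformation law of Christoffel symbols gives $|\partial^2\chi|\le C/D$. By interpolation, $|\partial\chi-I|\le C/D$ outside $N_{0.8r'}$.

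Put $\tilde\chi=\mathrm{id}+\xi\,(\chi-\mathrm{id})$, where $\xi=1$ on $N_{0.8r'}$, $\xi=0$ outside $N_{0.9r'}$ and $|\partial\xi|\le1$. This is a proper local diffeomorphism of $\Rr^3$, hence a diffeomorphism, and it satisfies the required estimate.
\end{proof}

\subsection{Proof of Proposition B}

Rescale so that $\rho=D^{-11}$. Then $r'=2D^7$ and $\tau'=T$.

\paragraph{Step 1: the host.}
Fix a smooth function $\lambda:[0,1]\to[0,1]$ which vanishes near the endpoints and equals $1$ outside a set of measure $e^{-D}$. Set
$$\ell'=\ell\,\Big(\int_0^1e^{-D\lambda}\Big)^{-1}\ge e^D\ell/2,\qquad\Gamma'=(\ell'/\ell)\,\Gamma .$$
Since $r'/r=2D^{18}\mu$ is polynomial in $D$, we have $\ell'/r'\ge2\ell/r$ for large $D$.

Around each edge of $\Gamma'$, take cylindrical coordinates with $y\in[0,\ell']$. On $\{x\le2\}$, define $H$ by the formula for $g_\lambda$, with $\lambda$ replaced by $\lambda(y/\ell')$. Elsewhere put $H=g_E$. For large $\ell$, the modified regions are far from each other and from the vertices. The metric $H$ is $B$-bi-Lipschitz to $g_E$, with $B=B(D)$.

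On $\{x\le1\}$ we have $H=dx^2+x^2d\theta^2+e^{-2D\lambda(y/\ell')}dy^2$. This is exactly flat, and the edge has length $\ell$. Reparametrising $y$ thus embeds $N_\rho(\Gamma)$ isometrically as a regular neighbourhood of $\Gamma'$.

\paragraph{Step 2: the flow of the host.}
Keep $D$ fixed and let $\ell\to\infty$, the graphs being arbitrary. For any choice of basepoints, $H$ subconverges smoothly, in the coordinates above, to one of the metrics $g_\lambda$. By~\eqref{eq:init}, the volume bound of Lemma~\ref{lem:str} and~\cite{CGT}, $H$ is therefore a host for large $\ell$.

Let $Q=Q(D)$ bound the curvature of all the flows $g_\lambda(t)$ on $[0,2T]$. Suppose that, along a sequence, $\sup|\Rm(H(t))|$ first reaches $Q+1$ at some time $t\le2T$. Take basepoints where this supremum is almost attained. The flows subconverge, and by uniqueness the limit is some $g_\lambda(t)$. This contradicts the choice of $Q$. So $H(t)$ exists on $[0,2T]$ for large $\ell$, and all its pointed limits are flows $g_\lambda(t)$.

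By Lemma~\ref{lem:str}, $H(t)$ is $CD^{12}$-regular on $(0,2T]$ for large $\ell$. Let $\Theta$ act by $\Theta_{\lambda(y/\ell')}$ on the discs of radius $D^7$ normal to each edge, and by the identity elsewhere. Its support lies in $N_{r'/2}(\Gamma')$, and its pointed limits are the maps $\Theta_\lambda\times\mathrm{id}$. Hence
\begin{equation}\label{eq:healed}
|\Theta_*H(T)-g_E|\le C/D
\end{equation}
for large $\ell$. These requirements on $\ell$ determine $\Lambda_0$.

\paragraph{Step 3: the flow of $G'=H[G]$.}
Proposition~A describes $G'(t)$ up to time $c_0\rho^2$. We continue the perturbation $k$ by Lemma~\ref{lem:stab}, with
$$\bar g=H(t),\quad t_1=c_0\rho^2/2,\quad t_2=2T,\quad K=D^{13}.$$
Here $E=0$ and $t_2/t_1\le CD^{34}$. By Assertion~3 of Proposition~A and the choice of $\mu$, we may take
$$e=C\mu^{-1/5}D^{34\alpha}=CD^{-50}.$$
It follows that $G'(t)=\chi_t^*(H(t)+k(t))$ exists up to time $2T$, and that for $t\ge c_0\rho^2$,
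$$|k|+\sqrt t\,|\nabla k|+t\,|\nabla^2k|\le D^{-20}.$$
With Assertion~1 of Proposition~A, this shows that $G'(t)$ is $D^{13}$-regular on $[2\tau,2T]$.

By~\eqref{eq:loc}, $H(t)$ is almost Euclidean outside $N_{0.55r'}(\Gamma')$. So $\chi_T$ moves points outside $N_{0.6r'}(\Gamma')$ by at most $C\rho+CD^{-20}\sqrt T$, and Lemma~\ref{lem:cut} applies with $\hat g=H(T)+k(T)$. By~\eqref{eq:healed}, the diffeomorphism $\psi'=(\Theta\circ\tilde\chi)^{-1}$ satisfies
$$|\psi'^*G'(\tau')-g_E|\le C/D\le\epsi_1 .$$
Thus $(\Gamma',\ell',r',G')$ is the required successor. \qed

\subsection{Proof of Proposition C}

\paragraph{Step 1: the host.}
After an isotopy, $f$ takes values in the interior of $N_{1/(4\Lambda)}(\Gamma_1')$. By a further isotopy we arrange that, for some $s>0$, the differential of $f$ at each point of $\Gamma_1$ is $s$ times an isometry. To do so, first make $f$ a similarity near each vertex. Next, add small meanders so that the images of all edges have the same length $s$. Then reparametrise, so that $f$ has speed $s$ along the edges and is a similarity of ratio $s$ on smaller balls around the vertices. Finally, straighten the normal derivative along each edge, using the Gram--Schmidt process and uniqueness of tubular neighbourhoods.

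Put $\ell'=\ell/s$, $r'=\ell'/\Lambda$ and $f_\ell(p)=\ell'f(p/\ell)$. Keep $\rho$ fixed and let $\ell\to\infty$. On $N_{3\rho}(\Gamma)$, the tensor $f_\ell^*g_E-g_E$ tends to zero uniformly with all its derivatives. Interpolating, we get a metric $H$ such that $f_\ell^*H=g_E$ on $N_\rho(\Gamma)$ and $H=g_E$ outside $f_\ell(N_{2\rho}(\Gamma))$. Moreover, $H-g_E$ tends to zero with all its derivatives. For large $\ell$, it is a host which is $\epsi_1$-close to $g_E$ and satisfies the second condition in the definition of a successor.

\paragraph{Step 2: the flow of $G'=H[G]$.}
By Proposition~A, for large $\ell$ the metric $G'(c_0\rho^2/2)$ is the pull-back of a metric which is $C\mu^{-1/5}$-close to $g_E$. Continue the latter by Ricci--DeTurck flow with the static background $g_E$. By~\eqref{eq:k2}, it exists forever and stays $C\mu^{-1/5}$-close to $g_E$. By~\eqref{eq:int} and Proposition~A, $G'(t)$ is $C$-regular for all $t\ge2\tau$.

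Up to time $\tau'$, the diffeomorphisms move points outside $N_{r'/2}(\Gamma')$ by at most $C\rho+C\mu^{-1/5}\sqrt{\tau'}$. Since $\tau'\to\infty$ with $\ell$, Lemma~\ref{lem:cut} applies for large $\ell$. The diffeomorphism $\psi'=\tilde\chi^{-1}$ makes $(\Gamma',\ell',r',G')$ a model, hence a successor. \qed

\medskip
This completes the proof of Theorem~\ref{thm:main}.

\section{Consequences and open questions}\label{sec:open}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:contr}]
A contractible open $3$-manifold satisfies (i) by Lemma~\ref{lem:topo}, hence (iii). Conversely, any immortal flow on a simply connected open $3$-manifold satisfies (ii). By (i) the manifold is aspherical, hence contractible.
\end{proof}

By Theorem~\ref{thm:main}, noncollapsed Type~III flows imply neither tameness nor finite generation of the fundamental group. For instance, an increasing union of solid tori, each winding twice around the next, has fundamental group $\Zz[1/2]$.

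The constant in the curvature bound cannot be made small. Suppose that a flow as in (iii) satisfies $\Ric\ge-b/(1+t)$ with $b<1/2$. Then lengths grow at most like $(1+t)^b$. So every compact set eventually lies in a ball of radius less than the injectivity radius, and $M$ is diffeomorphic to $\Rr^3$.

\subsection{Open questions}

Section~\ref{sec:obs} shows that an open $3$-manifold with an immortal flow is aspherical.

\begin{question}
Does every aspherical open $3$-manifold carry an immortal flow?
\end{question}

Our method does not reach the remaining case, in which there are closed incompressible surfaces. Their least areas are $O(t)$, so they cannot be made to outgrow the parabolic scale.

\begin{question}
Does the Whitehead manifold carry a complete expanding Ricci soliton?
\end{question}

\appendix
\section{Standard facts on Ricci and Ricci--DeTurck flow}

The \emph{flow} of a metric of bounded geometry is the unique maximal complete Ricci flow starting from it whose curvature is bounded on compact time intervals~\cite{Sh,CZ}.

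\paragraph{Pinching.}
In dimension $3$, every such flow satisfies $R\ge-3/(2t)$. The Hamilton--Ivey estimate~\cite{Ha,MT}, after rescaling, gives a universal $A\ge1$ such that
\begin{equation}\label{eq:HI}
|\Rm|\le A\,(R+A/t).
\end{equation}
For a symmetric $2$-tensor $h$, write $\Rm(h,h)=R_{ijkl}h^{il}h^{jk}$, with the sign such that $\Rm(g,g)=R$. Anderson and Chow~\cite{AC} proved that on any riemannian $3$-manifold,
\begin{equation}\label{eq:AC}
R\cdot\Rm(h,h)\le|\Ric|^2|h|^2 .
\end{equation}

\paragraph{Locality.}
Suppose that the $g(0)$-ball of radius $\sigma$ around a point is Euclidean. Then at this point, for all $j,p$ and all $t\le c\sigma^2$ at which the flow exists,
\begin{equation}\label{eq:loc}
|\partial^j(g(t)-g(0))|\le C_{j,p}\,\sigma^{-j}(t/\sigma^2)^p .
\end{equation}
Indeed, pseudolocality (\cite[10.3]{P1}, \cite{CTY}) bounds the curvature on a smaller ball. Shi's local estimates with initial derivative bounds~\cite[Ch.~3]{MT} then bound all space and time derivatives of the metric, down to $t=0$. All time derivatives vanish at $t=0$, and Taylor's formula applies.

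\paragraph{Ricci--DeTurck flow.}
We refer to~\cite{Sh,Si} and the appendix of~\cite{BK}. Let $\bar g(t)$ be a smooth family of complete metrics on a compact time interval, and put $E=\partial_t\bar g+2\Ric$. We assume that $\Rm$, $E$ and their first five derivatives are bounded. Norms, derivatives and curvatures refer to $\bar g$. A tensor $k$ is a \emph{Ricci--DeTurck perturbation} of $\bar g$ if $\hat g=\bar g+k$ solves
$$\partial_t\hat g=-2\Ric_{\hat g}+\mathcal L_W\hat g,\qquad W^m=\hat g^{ij}(\hat\Gamma^m_{ij}-\bar\Gamma^m_{ij}).$$
The Ricci flow with the same initial metric is the pull-back of $\hat g$ by the flow of $-W$, and $|W|\le C|\nabla k|$.

There is a universal $\epsi_0\in(0,10^{-2})$ such that the solution continues as long as $|k|\le\epsi_0$. It then satisfies
\begin{equation}\label{eq:k2}
\partial_t|k|^2\le\hat g^{ij}\nabla_i\nabla_j|k|^2-|\nabla k|^2+C|\Rm||k|^2+C|E||k|,
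\end{equation}
and, where $k\ne0$,
\begin{equation}\label{eq:k1}
(\partial_t-\Delta)|k|\le\frac{2\Rm(k,k)}{|k|}+C\big(|E|+|k||\nabla^2k|+|\nabla k|^2+|\Rm||k|^2\big).
\end{equation}
Finally, let $\delta\le\epsi_0$, and suppose that on $[t-\sigma^2,t]$ we have $|k|\le\delta$, $|\nabla^j\Rm|\le\sigma^{-2-j}$ and $|\nabla^jE|\le\delta\sigma^{-2-j}$ for $j\le5$. Interior parabolic estimates, applied after lifting by the exponential map, give at time $t$
\begin{equation}\label{eq:int}
\sigma|\nabla k|+\sigma^2|\nabla^2k|\le C\delta .
\end{equation}

\begin{thebibliography}{BBM2}
\small

\bibitem[AC]{AC} G.~Anderson, B.~Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. PDE 23 (2005).

\bibitem[Ba]{Ba} R.~Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow} (Introduction and Parts A--D), Geom. Topol. 22 (2018).

\bibitem[BK]{BK} R.~Bamler, B.~Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).

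\bibitem[BBM1]{BBM1} L.~Bessi\`eres, G.~Besson, S.~Maillot, \emph{Ricci flow on open 3-manifolds and positive scalar curvature}, Geom. Topol. 15 (2011).

\bibitem[BBM2]{BBM2} L.~Bessi\`eres, G.~Besson, S.~Maillot, \emph{Long time behaviour of Ricci flow on open 3-manifolds}, Comment. Math. Helv. 90 (2015).

\bibitem[CTY]{CTY} A.~Chau, L.-F.~Tam, C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem[CG]{CG} J.~Cheeger, M.~Gromov, \emph{Chopping Riemannian manifolds}, in Differential Geometry, Pitman Monogr. 52 (1991).

\bibitem[CGT]{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[CZ]{CZ} B.-L.~Chen, X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

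\bibitem[CLX]{CLX} O.~Chodosh, Y.~Lai, K.~Xu, \emph{3-manifolds with positive scalar curvature and bounded geometry}, arXiv:2502.09727.

\bibitem[Cl]{Cl} \emph{On the classification of 3-manifolds admitting positive scalar curvature}, preprint, arXiv:2612.20634.

\bibitem[GT]{GT} G.~Giesen, P.~Topping, \emph{Ricci flows with bursts of unbounded curvature}, arXiv:1302.5686.

\bibitem[Ha]{Ha} R.~Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999).

\bibitem[He]{He} J.~Hebda, \emph{Some lower bounds for the area of surfaces}, Invent. Math. 65 (1982).

\bibitem[KX]{KX} D.~Kazaras, K.~Xu, \emph{Drawstrings with flexibility in the Geroch conjecture}, preprint (2023).

\bibitem[LNN]{LNN} M.-C.~Lee, A.~Naber, R.~Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).

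\bibitem[Li]{Li} B.~List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008).

\bibitem[LS]{LS} J.~Lott, N.~Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. 89 (2014).

\bibitem[Mc1]{Mc1} D.~R.~McMillan, \emph{Cartesian products of contractible open manifolds}, Bull. Amer. Math. Soc. 67 (1961).

\bibitem[Mc2]{Mc2} D.~R.~McMillan, \emph{Some contractible open 3-manifolds}, Trans. Amer. Math. Soc. 102 (1962).

\bibitem[MT]{MT} J.~Morgan, G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. 3 (2007).

\bibitem[P1]{P1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[P2]{P2} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[SU]{SU} J.~Sacks, K.~Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).

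\bibitem[SSS]{SSS} O.~Schn\"urer, F.~Schulze, M.~Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. 16 (2008).

\bibitem[SY]{SY} R.~Schoen, S.-T.~Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).

\bibitem[Sh]{Sh} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[Si]{Si} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem[Wa]{Wa} J.~Wang, \emph{Topology of 3-manifolds with uniformly positive scalar curvature}, arXiv:2212.14383.

\bibitem[YZ]{YZ} J.~You, H.~Zhang, \emph{Topological rigidity of contractible 3-manifolds and handlebody interiors under nonnegative scalar curvature}, arXiv:2607.25015.

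\end{thebibliography}
\end{document}
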